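\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prp}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{crl*}{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{dfn}[lemma]{Definition}

\newcommand{\om}{\omega}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\smm}{\mathfrak{s}_{mm}}
\newcommand{\cofN}{\mathrm{cof}(\mathcal{N})}
\newcommand{\nonM}{\mathrm{non}(\mathcal{M})}
\newcommand{\Lim}{\mathrm{Lim}}
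\newcommand{\dom}{\operatorname{dom}}
\newcommand{\eps}{\varepsilon}

\title[Almost disjointness and its relatives]{Small cofinitary groups and compact partitions without small mad families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cardinals $\fa_e$, $\fa_p$, $\fa_g$ and $\fa_T$ are the least sizes of, respectively, a maximal eventually different family of functions, a maximal eventually different family of permutations, a maximal cofinitary group, and an uncountable partition of $2^\om$ into compact sets. Each of them is known to be consistently larger than the almost disjointness number $\fa$.

We show that all four can be smaller than $\fa$. No large cardinals are needed. In our model they are equal to $\aleph_2$, and so are $\cofN$, $\mathfrak{u}$, $\mathfrak{i}$ and the ideal independence number $\smm$, while $\fa=\mathfrak{c}$ is an arbitrary larger regular cardinal.
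\end{abstract}

\maketitle

\section{Introduction}

Two sets are {\em almost disjoint} if their intersection is finite, and $\fa$ is the least size of an infinite maximal almost disjoint ({\em mad}) family of infinite subsets of $\om$. The standard relatives of $\fa$ arise by prescribing the shape of the sets. Two functions in $\om^\om$ are {\em eventually different} if their graphs are almost disjoint. The least size of a maximal eventually different family of functions is $\fa_e$, and the corresponding number for permutations of $\om$ is $\fa_p$. A group of permutations of $\om$ is {\em cofinitary} if its elements are pairwise eventually different, and $\fa_g$ is the least size of a maximal cofinitary group. Finally, $\fa_T$ is the least size of an uncountable partition of $2^\om$ into compact sets. Such partitions correspond to almost disjoint families of binary trees, see \cite{Miller80, Spinas}.

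The comparison of these cardinals with $\fa$ goes back at least to \cite{Zhang, BSZ}, and one direction is well understood. Since $\nonM\leq\fa_e,\fa_p,\fa_g$ \cite{BSZ} and $\mathfrak{d}\leq\fa_T$ \cite{Spinas}, the first three exceed $\fa$ in the random model and the fourth does so in the Cohen model. To our knowledge it was open, for each of the four, whether $\ZFC$ proves it to be at least $\fa$.

The difficulty lies in the way $\fa$ is made large. Shelah \cite{Shelah} obtained $\mathfrak{d}=\mathfrak{u}<\fa$ from a measurable cardinal by taking ultrapowers of forcing notions, and $\mathfrak{d}<\fa$ without large cardinals by iterating along a template; see \cite{Brendle} for a survey. In both arguments a small family is extended by an average, or an isomorphic copy, of its members. This uses little about almost disjointness beyond the fact that it is a Borel relation, and it extends eventually different families and cofinitary groups just as well. The model of $\mathfrak{u}<\fa$ of Guzm\'an and Kalajdzievski \cite{GK} needs no large cardinals, but it has $\mathfrak{d}=\mathfrak{c}$. We give a method which distinguishes mad families from their relatives, and prove the following (see Theorem \ref{main}).

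\begin{thm*}
($V=L$) Let $\lambda>\aleph_2$ be regular. There is a ccc generic extension in which
$$\fa_e=\fa_p=\fa_g=\fa_T=\aleph_2<\fa=\mathfrak{c}=\lambda,$$
and moreover $\mathfrak{b}=\cofN=\mathfrak{u}=\mathfrak{i}=\smm=\aleph_2$.
\end{thm*}

\begin{crl*}
Each of $\fa_e$, $\fa_p$, $\fa_g$ and $\fa_T$ is independent of $\fa$.
\end{crl*}

Here $\mathfrak{u}$ and $\mathfrak{i}$ are the ultrafilter and independence numbers, and $\smm$ is the least size of an infinite maximal ideal independent family. The last clause of the theorem shows that $\fa$ can exceed, all at once, its four relatives, these three cardinals, and every entry of Cicho\'n's diagram. It includes the inequality $\smm<\fa$, asked about by Cancino-Manr\'iquez, Fischer and Switzer \cite{CFS}, and the inequality $\mathfrak{i}<\fa$ of Vaughan's problem \cite{Vaughan}. The value $\aleph_2$ in the theorem cannot be lowered, since Pelayo G\'omez \cite{Pelayo} recently proved that $\mathfrak{d}=\aleph_1$ implies $\fa=\aleph_1$.

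The feature of mad families which we exploit is that a member may be replaced by any of its infinite subsets without losing almost disjointness. Our forcing is a finite support iteration of length $\om_2$. Each proper initial segment is an increasing union of $\om_1$ complete subiterations, called {\em levels}, and the iteration is built one level at a time. At a coordinate of cofinality $\om_1$ we add pseudo-intersections $X_x$ of ultrafilters $\cW_x$, for $x<\lambda$. We decide how the $\cW_x$ continue to the next level only after the current level has been completed at all coordinates. Thus, if a set $A$ of the current level has infinite intersection with $\lambda$ many $X_x$, then for each suitable set $B$ of the next level we can steer one of these $X_x$ into $B$, so that $A\cap B$ is infinite. At a well chosen coordinate, a member of a given mad family therefore meets few of the relevant $X_x$.

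Several ingredients come from earlier work. Parallel finite support iterations are due to Blass and Shelah \cite{BS}, see also \cite{BF}, and Laver forcing with increasing ultrafilters is used in this way in \cite{Shelah}. Our levels are a variant of the sets given by Todor\v{c}evi\'c's $\rho$-function \cite{Todorcevic}; related systems of forcings along morasses appear in \cite{Irrgang}. The cofinitary group is obtained by the surgery of Horowitz and Shelah \cite{HS}, see also \cite{Schrittesser}. The treatment of $\mathfrak{i}$ and $\smm$ adapts the diagonalization filters of \cite{FS} and the complemented filters of \cite{CFS}.

Section 2 builds small maximal families from two combinatorial objects, and Section 3 defines the iteration. In Section 4 we evaluate $\fa$, and in Section 5 we evaluate $\fa_T$ and finish the proof. We end with some questions.

\subsection{Preliminaries}
For undefined cardinal characteristics and the standard inequalities between them see \cite{Blass, BJ}. We write $A\subseteq^*B$ if $A\setminus B$ is finite. A family of infinite sets is {\em ideal independent} if no member is almost contained in a finite union of other members. The {\em columns} of $\om\times\om$ are the sets $\{n\}\times\om$, and for a set of pairs $Y$ we put $Y_n=\{k:(n,k)\in Y\}$.

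All filters are proper filters on countably infinite sets and contain the cofinite sets. By $\cF^+$ we denote the family of sets meeting every member of $\cF$. The {\em sum} $\cF_0\oplus\cF_1\oplus\cF_2$ is the filter on the disjoint union of the underlying sets consisting of those sets whose $i$-th part is in $\cF_i$ for each $i$. If $\cU$ is an ultrafilter on $\om$, then $\cU\otimes\cU$ is the ultrafilter of all $Y\subseteq\om\times\om$ with $\{n:Y_n\in\cU\}\in\cU$. It contains no column, and no set all of whose sections $Y_n$ are finite.

For a filter $\cF$, the {\em Laver forcing} $\LL(\cF)$ consists of the trees of finite sequences which have a stem, and in which the set of immediate successors of each node extending the stem belongs to $\cF$. Two conditions are compatible exactly when their stems are comparable and the longer stem lies in both trees. So $\LL(\cF)$ is $\sigma$-centered. It adds a dominating real. The range of the generic branch, which we call the {\em generic set}, is almost contained in each member of $\cF$ and has infinite intersection with each ground model member of $\cF^+$.

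Let $M\subseteq N$ be transitive models of $\ZFC$, and let $\QQ\in M$ and $\QQ'\in N$ be posets. We write $\QQ\lessdot_M\QQ'$ if $\QQ=\QQ'\cap M$, the two orders and the two incompatibility relations agree on $\QQ$, and every predense subset of $\QQ$ lying in $M$ is predense in $\QQ'$. The next lemma is a rank argument in the style of \cite{BD}.

\begin{lemma}\label{laver}
Let $\cF$ be a filter in $M$ and $\cF'$ a filter in $N$ with $\cF'\cap M=\cF$. Let $O\in M$ be an open subset of $\LL(\cF)$, and suppose that every condition of $\LL(\cF)$ with stem $s$ has an extension in $O$. Then every $q\in\LL(\cF')$ with stem $s$ is compatible with a member of $O$. In particular, $\LL(\cF)\lessdot_M\LL(\cF')$.
\end{lemma}

\begin{proof}
In $M$, say that $t$ has rank $0$ if it is the stem of a member of $O$, and rank at most $\alpha$ if the set of $n$ for which $t^\frown n$ has rank below $\alpha$ is in $\cF^+$. If $t$ has no rank, then the set of $n$ for which $t^\frown n$ has no rank is in $\cF$. So if $s$ had no rank, there would be a condition with stem $s$ in which no node extending $s$ has a rank. Such a condition has no extension in $O$. Thus $s$ has a rank. Members of $\cF^+\cap M$ are in $(\cF')^+$, so we can lower the rank step by step inside $q$ until we reach the stem of some $p\in O$. This $p$ is compatible with $q$.
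\end{proof}

Apart from an initial Cohen forcing, our iterands are ccc posets whose elements are coded by reals. A condition in an iteration is a finite function whose values are nice names, forced by the trivial condition to belong to the iterands. We write $\PP\lessdot\PP'$ if $\PP$ is a complete suborder of $\PP'$. The following is standard, see \cite{BS, BF}.

\begin{lemma}\label{parallel}
Let $\langle\PP_i,\dot\QQ_i:i<\gamma\rangle$ and $\langle\PP'_i,\dot\QQ'_i:i<\gamma\rangle$ be finite support iterations. Suppose that whenever $\PP_i\lessdot\PP'_i$, either $\dot\QQ_i$ is trivial or $\PP'_i$ forces $\dot\QQ_i\lessdot_{V^{\PP_i}}\dot\QQ'_i$. Then $\PP_i\lessdot\PP'_i$ for all $i\leq\gamma$.
\end{lemma}

\section{Small Maximal Families}

In this section $\mu\leq\mathfrak{c}$ is a regular uncountable cardinal, and $\{a_\alpha:\alpha<\mu\}$ is an almost disjoint family of infinite subsets of $\om$.

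Let $\Gamma$ be the free group on generators $\gamma_\alpha$, $\alpha<\mu$. We first fix an action of $\Gamma$ on $\om$. Free groups are residually finite, so for each $n$ the free group on $2^n$ has a homomorphism into a finite group $I_n$ whose kernel contains no nontrivial reduced word of length at most $n$. Enlarging the groups, we may assume that
\begin{equation}\label{growth}
|I_n|\geq n+\sum_{j<n}|I_j|.
\end{equation}
Identify $I_0,I_1,\dots$ with consecutive intervals partitioning $\om$. Choose distinct $\eta_\alpha\in2^\om$, and let $\gamma_\alpha$ act on $I_n$ as left multiplication by the image of $\eta_\alpha{\restriction}n$. Every $w\in\Gamma$ maps each $I_n$ onto itself, and if $w\neq1$ then $w$ has only finitely many fixed points. We identify $w$ with its graph. Put $\hat a_\alpha=\bigcup_{n\in a_\alpha}I_n$.

\begin{dfn}\label{hitting}
Let $\cH$ be the filter on $\om\times\om$ generated by the complements of the columns and the complements of the elements of $\Gamma$. A {\em hitting sequence} is a sequence of sets $h_\alpha\subseteq\hat a_\alpha\times\om$, $\alpha<\mu$, such that:
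\begin{enumerate}
\item[(H1)] $h_\alpha\cap w$ is finite for every $w\in\Gamma$;
\item[(H2)] if $(m,k)$ and $(m',k')$ are distinct elements of $h_\alpha$ and $m\leq m'$, then $m'$ lies in a later interval than both $m$ and $k$;
\item[(H3)] for every $R\subseteq\om\times\om$ there is $\alpha$ such that either $R\cap h_\alpha$ is infinite or $R\cap(\hat a_\alpha\times\om)\notin\cH^+$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{groups}
If there is a hitting sequence, then $\fa_e,\fa_p,\fa_g\leq\mu$.
\end{thm}

\begin{proof}
We begin with $\fa_e$. By (H2), $h_\alpha$ is a partial function whose domain has at most one point in each interval. For $w=\gamma_\alpha$ let $f_w$ agree with $h_\alpha$ on $\dom h_\alpha$ and with $w$ elsewhere. For all other $w\in\Gamma$ let $f_w=w$. These functions are pairwise eventually different, by (H1) and because the sets $\hat a_\alpha$ are almost disjoint.

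Given $g\in\om^\om$, apply (H3) to its graph. If $g\cap h_\alpha$ is infinite, then so is $g\cap f_{\gamma_\alpha}$. Otherwise there are $w_1,\dots,w_r\in\Gamma$ which cover $g{\restriction}I_n$ for almost all $n\in a_\alpha$. Each $f_{w_i}$ differs from $w_i$ in at most one point of $I_n$, so $g$ agrees with some $f_{w_i}$ infinitely often. Thus $\{f_w:w\in\Gamma\}$ is maximal.

Now call a pair $(m,k)$ {\em upward} if $k$ lies in the same interval as $m$ or in a later one. Let $h^+_\alpha$ be the set of upward $(m,k)\in h_\alpha$ with $k\neq\gamma_\alpha(m)$. The last requirement excludes only finitely many pairs. For $(m,k)\in h^+_\alpha$ put $m^*=\gamma_\alpha^{-1}(k)$. By (H2), distinct pairs in $h^+_\alpha$ involve disjoint sets of intervals. So we obtain a permutation $\pi_\alpha$ by setting
$$\pi_\alpha(m)=k,\qquad\pi_\alpha(m^*)=\gamma_\alpha(m)\qquad\text{for }(m,k)\in h^+_\alpha,$$
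and letting $\pi_\alpha$ agree with $\gamma_\alpha$ elsewhere. Let $w\mapsto\tilde w$ be the homomorphism on $\Gamma$ which sends $\gamma_\alpha$ to $\pi_\alpha$, and let $\tilde\Gamma$ be its image.

\begin{claim}
If $w\neq1$, then $\tilde w$ has only finitely many fixed points.
\end{claim}

\begin{proof}
Let $w$ be a reduced word of length $\ell$ in the generators $\gamma_\alpha$, $\alpha\in J$, where $J$ is finite. Let $\Delta$ be the multigraph on $\om$ with an edge labelled $\alpha$ from $j$ to $\gamma_\alpha(j)$, for all $j\in\om$ and $\alpha\in J$. Define $\tilde\Delta$ in the same way from the $\pi_\alpha$. Edges may be traversed in either direction, and loops and double edges count as cycles. For all large $n$:
\begin{enumerate}
\item[(i)] $n\in a_\alpha$ for at most one $\alpha\in J$;
\item[(ii)] $\Delta$ has no cycle of length at most $\ell$ in $I_n$;
\item[(iii)] if $\alpha\in J$, $(m,k)\in h_\alpha$ and $m\in I_n$, then no path of length at most $\ell+2$ joins $m$ to $k$ in $\Delta$.
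\end{enumerate}
Here (iii) follows from (H1). A fixed point of $\tilde w$ gives a closed walk of length $\ell$ in $\tilde\Delta$ without backtracking, and such a walk contains a cycle. So if the claim fails, there is a cycle $C$ in $\tilde\Delta$ of length at most $\ell$ such that the first interval $I_n$ which it meets satisfies (i)--(iii).

Each $(m,k)\in h^+_\alpha$ removes two edges of $\Delta$ and creates two {\em new} edges, one joining $m$ to $k$ and one joining $\gamma_\alpha(m)$ to $m^*$. The other edges of $\tilde\Delta$ are {\em old}, and they stay within intervals. By (ii), $C$ has a new edge with an endpoint in $I_n$. Since the pairs are upward and $n$ is minimal, any such edge comes from a pair $(m,k)\in h^+_\alpha$ with $m\in I_n$. By (i) and (H2), both $\alpha$ and this pair are unique. By (ii) and (iii), the points $m,\gamma_\alpha(m),k,m^*$ are distinct.

Take such a new edge of $C$, and let $u$ be its endpoint in $\{m,\gamma_\alpha(m)\}$. Follow $C$ from $u$, away from this edge, until the next new edge begins, say at $v$. The path from $u$ to $v$ consists of old edges, so $v\in I_n$ and $v\in\{m,\gamma_\alpha(m),k,m^*\}$. By (iii), $v$ is neither $k$ nor $m^*$. As $u$ lies on only one of the two new edges, $v\neq u$. Hence the path joins $m$ to $\gamma_\alpha(m)$. Together with the removed edge between these points, it forms a cycle contradicting (ii).
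\end{proof}

Thus $\tilde\Gamma$ is a cofinitary group of size $\mu$. It remains to show that every permutation $g$ agrees infinitely often with an element of $\tilde\Gamma$. Then $\tilde\Gamma$ is maximal both as a cofinitary group and as an eventually different family of permutations.

Apply (H3) to the set $R$ of upward pairs in $g$. If $R\cap h_\alpha$ is infinite, then so is $g\cap\pi_\alpha$. Otherwise there are $w_1,\dots,w_r\in\Gamma$ which cover $R\cap(I_n\times\om)$ for almost all $n\in a_\alpha$. This set has at least $n$ elements, by \eqref{growth} and the injectivity of $g$. On the other hand, $\pi_\beta^{\pm1}$ differs from $\gamma_\beta^{\pm1}$ in at most two points of each interval. So $\tilde w_i$ differs from $w_i$ in at most $2|w_i|$ points of $I_n$, where $|w_i|$ is the length of $w_i$. It follows that $g$ agrees with some $\tilde w_i$ infinitely often.
\end{proof}

The second object takes care of $\mathfrak{u}$, $\mathfrak{i}$ and $\smm$. Let $\Omega$ be the disjoint union of countably infinite sets $\Omega_0=\om$, $\Omega_1$ and $\Omega_2$. Fix an independent family $\{r_\alpha:\alpha<\mu\}$ on $\Omega_1$ and an almost disjoint family $\{b_\alpha:\alpha<\mu\}$ of infinite subsets of $\Omega_2$. For a finite partial function $e$ from $\mu$ to $2$, let $r^e\subseteq\Omega_1$ be the corresponding Boolean combination of the $r_\alpha$. Let $\sB$ consist of $\Omega_0$, all the sets $r^e$, and all the sets $b_\alpha$.

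\begin{dfn}
A {\em deciding tower} is a $\subseteq^*$-decreasing sequence $\langle t_\alpha:\alpha<\mu\rangle$ of subsets of $\Omega$ such that:
\begin{enumerate}
\item $t_\alpha\cap b$ is infinite for all $\alpha<\mu$ and $b\in\sB$;
\item for every $Y\subseteq\Omega$ there is $\alpha$ such that either $Y\cap t_\alpha$ is finite, or $b\cap t_\alpha\subseteq^*Y$ for some $b\in\sB$.
\end{enumerate}
\end{dfn}

\begin{prp}\label{towers}
If there is a deciding tower, then $\mathfrak{u},\mathfrak{i},\smm\leq\mu$.
\end{prp}

\begin{proof}
If $Y\subseteq\Omega_i$, then the set $b$ in (2) must be contained in $\Omega_i$. In particular, the sets $t_\alpha\cap\Omega_0$ generate an ultrafilter.

Put $A_\alpha=r_\alpha\cap t_\alpha$, and let $A^e\subseteq\Omega_1$ be the Boolean combinations of these sets. If $\beta$ is above $\dom e$, then $A^e\cap t_\beta=^*r^e\cap t_\beta$. So the $A_\alpha$ are independent. Let $Y\subseteq\Omega_1$. If $Y\cap t_\alpha$ is finite, then so is $Y\cap A_\alpha$. If $r^e\cap t_\alpha\subseteq^*Y$, then $A^e\cap A_\beta\subseteq^*Y$ for all large $\beta$. Thus the family is maximal independent on $\Omega_1$.

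Put $J_\alpha=b_\alpha\cup(\Omega_2\setminus t_\alpha)$. Given a finite $F\subseteq\mu\setminus\{\alpha\}$, the set $J_\alpha\setminus\bigcup_{\gamma\in F}J_\gamma$ almost contains $b_\alpha\cap t_\beta$ for all large $\beta$. So the $J_\alpha$ are ideal independent. Let $Y\subseteq\Omega_2$. If $Y\cap t_\alpha$ is finite, then $Y\subseteq^*J_\alpha$. Otherwise $b_\alpha\cap t_\beta\subseteq^*Y$ for some $\alpha<\beta$, and then $J_\alpha\subseteq^*J_\beta\cup Y$. Thus the family is maximal ideal independent on $\Omega_2$.
\end{proof}

The tower will be obtained by diagonalizing filters of the following kind. A filter $\cF$ on $\Omega$ is {\em $\sB$-maximal} if it is maximal subject to $\sB\subseteq\cF^+$. By Zorn's lemma, every filter with $\sB\subseteq\cF^+$ extends to a $\sB$-maximal one.

\begin{lemma}\label{Bmax}
Let $\cF$ be $\sB$-maximal in a model $M$.
\begin{enumerate}
\item $\{Z\cap\om:Z\in\cF\}$ is an ultrafilter on $\om$ in $M$.
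\item If $\cF'\supseteq\cF$ is a filter in a larger model and $\sB\subseteq(\cF')^+$, then $\cF'\cap M=\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $M$, every $Y\in\cF^+$ contains a set $b\cap Z$ with $b\in\sB$ and $Z\in\cF$, since otherwise $\Omega\setminus Y$ could be added to $\cF$. For (1), apply this to whichever of $Y\subseteq\om$ and $\om\setminus Y$ is in $\cF^+$. For (2), note that $b\cap Z\in(\cF')^+$.
\end{proof}

\section{A Coherent System of Iterations}

From now on $\kappa$ is a regular uncountable cardinal, $\mu=\kappa^+$, and $\lambda>\mu$ is regular with $\lambda^{\aleph_0}=\lambda$. The reader may take $\kappa=\om_1$. Let $\Lim$ be the set of nonzero limit ordinals below $\mu$. Let $S$ be the set of those of cofinality $\kappa$, and let $E=\Lim\setminus S$. We assume $\square_\kappa$ and $\diamondsuit(S)$, which hold in $L$. That is, we have:
\begin{itemize}
\item clubs $c_z\subseteq z$ of order type at most $\kappa$, for $z\in\Lim$, such that $c_y=c_z\cap y$ whenever $y<z$ is a limit point of $c_z$;
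\item functions $\varphi_\xi:\xi\to\xi$ and $\psi_\xi:\xi\to\kappa$, for $\xi\in S$, such that for all $\varphi:\mu\to\mu$ and $\psi:\mu\to\kappa$ there is $\xi\in S$ with $\varphi{\restriction}\xi=\varphi_\xi$ and $\psi{\restriction}\xi=\psi_\xi$.
\end{itemize}

\subsection{The levels}
The set $T^\delta_z$ below will be the set of coordinates of level $\delta$ of the first $z$ steps of the iteration.

\begin{lemma}\label{levels}
There are clubs $C_z\subseteq\kappa$ and sets $T^\delta_z\subseteq z$, for $z<\mu$ and $\delta\in C_z$, such that $\langle T^\delta_z:\delta\in C_z\rangle$ is increasing with union $z$ and the following hold.
\begin{enumerate}
\item[(a)] If $z>0$, then $0\in T^\delta_z$. If $z=y+1$, then $y\in T^\delta_z$. If $z\in E$, then $T^\delta_z$ is cofinal in $z$.
\item[(b)] If $y\in T^\delta_z$, then $\delta\in C_y$ and $T^\delta_y=T^\delta_z\cap y$.
\item[(c)] If $y\in E$, then $\min C_y\notin C_{y+1}$.
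\item[(d)] Let $\xi\in S$ and $\delta\in C_\xi$. Write $\xi_\delta=\sup T^\delta_\xi$, and let $\delta'$ be the next element of $C_\xi$. Then $\xi_\delta\in E$, $\min C_{\xi_\delta}=\delta$, $T^\delta_{\xi_\delta}=T^\delta_\xi$, and $\xi_\delta+1\in T^{\delta'}_\xi$.
\item[(e)] For all $\varphi:\mu\to\mu$ and $\psi:\mu\to\kappa$ there is $\xi\in S$ such that $\varphi(\xi_\delta)\in T^{\delta'}_\xi$ and $\psi(\xi_\delta)\leq\delta'$ for all $\delta\in C_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix injections $j_z:z\to\kappa$. For $z\notin\Lim$ let $f_z=j_z$. For $z\in\Lim$ and $\beta<z$ let
$$f_z(\beta)=\max\{\operatorname{otp}(c_z\cap\beta),\,j_v(\beta)\},\qquad\text{where }v=\min(c_z\setminus(\beta+1)).$$
For every $\delta<\kappa$ put $T^\delta_z=\{\beta<z:f_z(\beta)<\delta\}$. These sets have size less than $\kappa$ and form a continuous increasing chain with union $z$. If $y<z$ is a limit point of $c_z$, then $f_y=f_z{\restriction}y$, so $T^\delta_y=T^\delta_z\cap y$ for all $\delta$. For arbitrary $y<z$ this equality holds for a club of $\delta$.

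We define $C_z$ by recursion on $z$. Let $C^0_z$ be the set of all $\delta<\kappa$ satisfying (a) and (b). It is a final segment of a diagonal intersection of clubs, and hence a club. If $z=y+1$ with $y\in E$, let $C_z=C^0_z\setminus(\min C_y+1)$. For all other $z\notin S$, let $C_z=C^0_z$.

Let $\xi\in S$, and let $\langle\xi_\delta:\delta<\kappa\rangle$ enumerate $c_\xi$ increasingly. Then $T^\delta_\xi\subseteq\xi_\delta$ for all $\delta$, and $T^\delta_\xi$ is cofinal in $\xi_\delta$ for a club of limit ordinals $\delta\in C^0_\xi$. For such $\delta$, the ordinal $y=\xi_\delta$ is in $E$ and is a limit point of $c_\xi$. So $T^\delta_y=T^\delta_\xi$, and therefore $\delta\in C^0_y=C_y$. For $\eps<\delta$ the set $T^\eps_y\subseteq\xi_\eps$ is bounded in $y$, so $\delta=\min C_y$. Let $C_\xi$ be a club of such $\delta$ which is so sparse that $\xi_\delta+1$ and $\varphi_\xi(\xi_\delta)$ belong to $T^{\delta'}_\xi$ and $\psi_\xi(\xi_\delta)\leq\delta'$, for all $\delta\in C_\xi$. This gives (d) and (e).
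\end{proof}

By (a) and (b), if $y+1\in T^\delta_z$ then $y\in T^\delta_z$. We add a top level by setting $C^*_z=C_z\cup\{\kappa\}$ and $T^\kappa_z=z$.

\subsection{The shape of the iteration}
For $z<\mu$ and $\delta\in C^*_z$ we define a poset $\PP^\delta_z$ and a $\PP^\delta_z$-name $\dot\QQ^\delta_z$. The poset $\PP^\delta_z$ is the finite support iteration of $\langle\dot\QQ^\delta_y:y\in T^\delta_z\rangle$. This makes sense by (b), since its part below $y$ is $\PP^\delta_y$. We write $V^\delta_z$ for the extension by $\PP^\delta_z$. We describe objects in $V^\delta_z$, with the understanding that names for them are fixed.

The iterand $\QQ^\delta_0$ is the forcing adding $\lambda$ Cohen reals, for every $\delta$. In its extension, fix an almost disjoint family $\{a_x:x<\lambda\}$ of infinite subsets of $\om$, as well as the action of $\Gamma$ and the family $\sB$ from Section 2. These objects belong to every $V^\delta_z$ with $z>0$. The filter $\cH$ is reinterpreted in each model from its generators.

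All later iterands will be $\sigma$-linked posets of reals. So each $\PP^\delta_z$ is ccc and has at most $\lambda$ nice names for reals. We will ensure:
\begin{enumerate}
\item[(R1)] If $\eps<\delta$ are in $C^*_z$, then $\QQ^\eps_z\lessdot_{V^\eps_z}\QQ^\delta_z$.
\end{enumerate}
By Lemma \ref{parallel}, (R1) at the coordinates below $z$ implies
\begin{equation}\label{complete}
\PP^\eps_y\lessdot\PP^\delta_z\qquad\text{whenever }\eps\leq\delta\text{ and }T^\eps_y\subseteq T^\delta_z.
\end{equation}
In particular, the generic object added at a coordinate does not depend on the level.

For $z\in\Lim$ we will choose in $V^\delta_z$ a filter $\cF^\delta_z$ on $\Omega$ and a sequence $\langle\cW^\delta_{z,x}:x<\lambda\rangle$ of ultrafilters on $\om\times\om$. Let $\cK^\delta_z$ be the filter of all $Y\subseteq\om\times(\om\times\om)$ such that for every $x<\lambda$,
$$Y_n\in\cW^\delta_{z,x}\quad\text{for all but finitely many }n\in a_x.$$
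The iterand is
$$\QQ^\delta_z=\LL(\cF^\delta_z\oplus\cH\oplus\cK^\delta_z).$$
Let $t_z$, $H_z$ and $K_z$ be the three parts of its generic set, and put
$$X_{z,x}=\bigcup_{n\in a_x}(K_z)_n\subseteq\om\times\om.$$

\begin{lemma}\label{pseudo}
The set $X_{z,x}$ is infinite and is almost contained in every member of $\cW^\delta_{z,x}$.
\end{lemma}

\begin{proof}
Let $Z\in\cW^\delta_{z,x}$. The set $a_x\times Z$ is in $(\cK^\delta_z)^+$, so $X_{z,x}$ meets $Z$. Taking $Z$ cofinite shows that $X_{z,x}$ is infinite. Since the sets $a_{x'}$ with $x'\neq x$ are almost disjoint from $a_x$, the set $\{(n,k):n\notin a_x\text{ or }k\in Z\}$ belongs to $\cK^\delta_z$. It almost contains $K_z$, so $X_{z,x}\subseteq^*Z$.
\end{proof}

The remaining requirements, for $z\in\Lim$, are:
\begin{enumerate}
\item[(R2)] $\cF^\delta_z$ is $\sB$-maximal in $V^\delta_z$, it includes $\cF^\eps_z$ for all $\eps<\delta$ in $C_z$, and $t_y\in\cF^\delta_z$ for all $y\in\Lim\cap T^\delta_z$.
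\item[(R3)] $\cW^\eps_{z,x}\subseteq\cW^\delta_{z,x}$ for all $\eps<\delta$ in $C_z$ and all $x<\lambda$.
\end{enumerate}
By Lemmas \ref{Bmax} and \ref{laver}, these imply (R1) at $z$. Note also that (R2) gives
\begin{equation}\label{tower}
\cF^\delta_y\subseteq\cF^\delta_z\quad\text{and}\quad t_z\subseteq^*t_y\qquad\text{for }y\in\Lim\cap T^\delta_z.
\end{equation}
Let $\cU^\delta_z$ be the ultrafilter on $\om$ given by $\cF^\delta_z$ as in Lemma \ref{Bmax}, and let $\cW^\delta_z=\cU^\delta_z\otimes\cU^\delta_z$, computed in $V^\delta_z$. These ultrafilters increase with $\delta$. The ultrafilter $\cW^\delta_z$ is the default value of $\cW^\delta_{z,x}$.

\subsection{The recursion}
The order of the construction is essential. We proceed by recursion on $\delta\leq\kappa$. At {\em stage} $\delta$ we first define $\dot\QQ^\delta_z$ for all $z$ with $\delta\in C^*_z$, by recursion on $z$. After that, for each $\xi\in S$ with $\delta\in C_\xi$, some ordinals $x<\lambda$ receive a {\em $\xi$-label} $(\delta,\zeta)$, where $\zeta<\lambda$. No $x$ receives more than one $\xi$-label. We now describe stage $\delta$.

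\medskip\noindent{\em The filters $\cF^\delta_z$.}
Suppose that $z\in E$. By (b) and \eqref{tower}, the sets $t_y$ with $y\in\Lim\cap T^\delta_z$ form a $\subseteq^*$-decreasing chain. Each of them has infinite intersection with each member of $\sB$. If $\delta=\min C_z$, let $\cF^\delta_z$ be any $\sB$-maximal filter containing them.

If $z\in E$ and $\delta>\delta_0=\min C_z$, let $\cF^\delta_z$ be any $\sB$-maximal filter including the earlier $\cF^\eps_z$. The set $T^{\delta_0}_z$ is cofinal in $z$ and closed under immediate predecessors. So for each $y\in\Lim\cap T^\delta_z$ there is $v\geq y$ in $\Lim\cap T^{\delta_0}_z$. Then $t_v\subseteq^*t_y$ and $t_v\in\cF^{\delta_0}_z$, so (R2) holds.

Suppose that $z=\xi\in S$ and $\delta<\kappa$. By (d), $\PP^\delta_\xi=\PP^\delta_{\xi_\delta}$, and we put $\cF^\delta_\xi=\cF^\delta_{\xi_\delta}$. If $\eps<\delta$ is in $C_\xi$, then $\xi_\eps\in T^\delta_\xi=T^\delta_{\xi_\delta}$, and so
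$$\cF^\eps_\xi=\cF^\eps_{\xi_\eps}\subseteq\cF^\delta_{\xi_\eps}\subseteq\cF^\delta_{\xi_\delta}=\cF^\delta_\xi.$$
Thus (R2) holds. Finally, $\cF^\kappa_\xi$ is any $\sB$-maximal filter including all the earlier $\cF^\eps_\xi$.

\medskip\noindent{\em The ultrafilters $\cW^\delta_{z,x}$.}
If $z\in E$, or if $z\in S$ and $x$ has no $z$-label yet, let $\cW^\delta_{z,x}=\cW^\delta_z$.

Suppose that $z=\xi\in S$ and that $\delta=\eps'$ is the successor of $\eps$ in $C_\xi$. List as $\langle\dot B^{\xi,\eps}_\zeta:\zeta<\lambda\rangle$ all nice $\PP^\delta_\xi$-names for subsets of $\om\times\om$ which are forced to meet every member of $\cW^\eps_\xi$. If $x$ has the $\xi$-label $(\eps,\zeta)$, then $\cW^\eps_{\xi,x}=\cW^\eps_\xi$, and we let $\cW^\delta_{\xi,x}$ be an ultrafilter including $\cW^\eps_\xi\cup\{B^{\xi,\eps}_\zeta\}$.

In all remaining cases, let $\cW^\delta_{\xi,x}$ be any ultrafilter including the earlier $\cW^\eps_{\xi,x}$. Then (R3) holds.

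\medskip\noindent{\em Successor coordinates.}
For $Z\subseteq2^\om$ let $\mathbb{F}(Z)$ be the usual forcing which makes $Z$ a relative $F_\sigma$ set, see \cite{Miller95}. Its conditions are the finite sets $p\subseteq\om\times(Z\cup2^{<\om})$ such that $s\not\subseteq\eta$ whenever $(n,s),(n,\eta)\in p$ with $s\in2^{<\om}$ and $\eta\in Z$. It is ordered by reverse inclusion and is $\sigma$-centered. It adds the compact sets
$$D_n=2^\om\setminus\bigcup\{[s]:(n,s)\text{ belongs to a condition in the generic filter}\}.$$
Density arguments show that the $D_n$ are nowhere dense and cover $Z$. Moreover, each $D_n$ is disjoint from every ground model compact set which misses $Z$. Indeed, such a set is covered by finitely many $[s]$ which avoid the finitely many points mentioned in a given condition.

For $y\in E$ let $\eps=\min C_y$ and $M_y=V^\eps_y$. The iterand at $y+1$ is
$$\QQ^\delta_{y+1}=\mathbb{A}^{M_y}\times\mathbb{F}(Z_y),$$
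where $\mathbb{A}^{M_y}$ is the amoeba forcing of $M_y$ and $Z_y$ is defined next. Write $D_{y,n}$ for the compact sets added by the second factor, and $D_y=\bigcup_nD_{y,n}$. Put
$$R_y=\{v\in E:v+1\in T^\eps_y\}\cup\{\xi_\eps:\xi\in S\cap T^\eps_y\},$$
$$Z_y=(2^\om\cap M_y)\setminus\bigcup_{v\in R_y}D_v.$$
If $\delta\in C^*_{y+1}$, then $\delta\in C^*_y$ and $\delta>\eps$ by (a)--(c). Hence $v+1\in T^\delta_y$ for all $v\in R_y$, by (b) and (d). So $Z_y$ belongs to $V^\delta_{y+1}$. The iterand is the same $\sigma$-linked poset at all levels, and (R1) is trivial. At all other successor coordinates the iterand is trivial.

\medskip\noindent{\em The labels.}
Now all posets $\PP^\delta_z$ of stage $\delta$ have been defined. Let $\xi\in S$ with $\delta\in C_\xi$. Suppose that $\delta\in C_z$, that $\xi\in T^\delta_z$, and that $\dot A$ is a nice $\PP^\delta_z$-name for a subset of $\om\times\om$. Let $\Lambda^\delta_\xi(\dot A)$ be the set of those $x<\lambda$ which received no $\xi$-label before stage $\delta$ and for which
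$$\PP^\delta_z\text{ does not force that }\dot A\cap\dot X_{\xi,x}\text{ is finite.}$$
As $z$ and $\dot A$ vary, we get at most $\lambda$ sets. If none of them has size $\lambda$, we assign no labels. Otherwise let $\langle(\Lambda_i,\zeta_i):i<\lambda\rangle$ list all pairs consisting of one of these sets of size $\lambda$ and an ordinal below $\lambda$. Choose distinct $x_i\in\Lambda_i$ with $x_i>i$, and give $x_i$ the $\xi$-label $(\delta,\zeta_i)$.

\medskip
This completes the recursion. Let $\PP$ be the finite support iteration of $\langle\dot\QQ^\kappa_z:z<\mu\rangle$. It is ccc and forces $\mathfrak{c}=\lambda$, and every $\PP^\delta_z$ is a complete suborder of $\PP$.

\begin{lemma}\label{union}
For every $z<\mu$ we have $\PP^\kappa_z=\bigcup_{\delta\in C_z}\PP^\delta_z$. Hence, given a nice $\PP$-name for a real, for all large $z$ it is a $\PP^\delta_z$-name for all large $\delta\in C_z$. In particular, every real of the extension belongs to $M_y$ for some $y\in E$.
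\end{lemma}

\begin{proof}
We use induction on $z$. Let $p\in\PP^\kappa_z$ and $y\in\dom p$. The name $p(y)$ involves only countably many conditions. By the induction hypothesis it is a $\PP^\delta_y$-name for all large $\delta\in C_y$, and by (R1) it names an element of $\QQ^\delta_y$. Also $\dom p\subseteq T^\delta_z$ for all large $\delta\in C_z$. So $p\in\PP^\delta_z$ for all large $\delta\in C_z$. The second statement follows since nice names are countable. For the third, take $z=\xi\in S$ and note that $V^\delta_\xi=M_{\xi_\delta}$ by (d).
\end{proof}

\section{Large Mad Families}

The labels were chosen to make the following lemma true.

\begin{lemma}\label{steering}
Let $\xi\in S$.
\begin{enumerate}
\item There are $\lambda$ many $x<\lambda$ which never receive a $\xi$-label.
\item Suppose that $\delta\in C_z$ and $\xi\in T^\delta_z$. Let $\dot A$ be a nice $\PP^\delta_z$-name and $\dot B$ a nice $\PP^{\delta'}_\xi$-name for subsets of $\om\times\om$, where $\delta'$ is the successor of $\delta$ in $C_\xi$. If $\PP$ forces that $\dot B$ meets every member of $\cW^\delta_\xi$ and that $\dot A\cap\dot B$ is finite, then $|\Lambda^\delta_\xi(\dot A)|<\lambda$.
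\end{enumerate}
\end{lemma}

\begin{proof}
(1) At each stage the map $x_i\mapsto i$ is injective and regressive, so the set of ordinals labelled at that stage is nonstationary in $\lambda$. There are only $\kappa<\lambda$ stages.

(2) We have $\dot B=\dot B^{\xi,\delta}_\zeta$ for some $\zeta$. If $\Lambda^\delta_\xi(\dot A)$ has size $\lambda$, then it contains some $x$ with the $\xi$-label $(\delta,\zeta)$. Then $\dot B$ is forced to belong to $\cW^{\delta'}_{\xi,x}$, and so to almost contain $\dot X_{\xi,x}$, by Lemma \ref{pseudo}. Hence $\PP$ forces that $\dot A\cap\dot X_{\xi,x}$ is finite. Both names are $\PP^\delta_z$-names and $\PP^\delta_z\lessdot\PP$, so $\PP^\delta_z$ forces this too. This contradicts $x\in\Lambda^\delta_\xi(\dot A)$.
\end{proof}

\begin{thm}\label{mad}
$\PP$ forces $\fa=\lambda$.
\end{thm}

\begin{proof}
Countably many members of a mad family can be changed finitely so that they partition $\om$, and can then be identified with the columns of $\om\times\om$. So if the theorem fails, there are $p\in\PP$, $\nu<\lambda$ and nice names $\dot A_i$, $i<\nu$, such that $p$ forces the following: the sets $\dot A_i$ have finite sections, and together with the columns they form a mad family on $\om\times\om$. We may assume that every $\dot A_i$ is empty when $p$ is not in the generic filter $G$.

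Let $y\in E$. By Lemma \ref{pseudo}, $X_{y,0}$ is an infinite pseudo-intersection of $\cW^\kappa_y$, so it is almost disjoint from every column. If $p\in G$, let $B_y$ be the first $A_i$ which has infinite intersection with $X_{y,0}$. If $p\notin G$, let $B_y=\om\times\om$. In either case $B_y$ meets every member of $\cW^\kappa_y$.

By Lemma \ref{union}, there are $\varphi(y)<\mu$ and $\psi(y)\in C_{\varphi(y)}$ such that $B_y$ has a nice $\PP^{\psi(y)}_{\varphi(y)}$-name $\dot B_y$. Extend $\varphi$ and $\psi$ arbitrarily to $\mu$, and take $\xi\in S$ as in Lemma \ref{levels}(e). Let $\delta\in C_\xi$. By (b) and \eqref{complete}, $\dot B_{\xi_\delta}$ is a $\PP^{\delta'}_\xi$-name. It is forced to meet every member of $\cW^\delta_\xi$, because $\cW^\delta_\xi=\cW^\delta_{\xi_\delta}\subseteq\cW^\kappa_{\xi_\delta}$.

\begin{claim}
The condition $p$ forces that the sets $B_{\xi_\delta}$, $\delta\in C_\xi$, are pairwise distinct.
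\end{claim}

\begin{proof}
Let $\delta<\eps$ be in $C_\xi$. The set $B_{\xi_\delta}$ belongs to $V^\eps_\xi$ and has finite sections. So its complement belongs to $\cW^\eps_\xi$, and therefore meets $B_{\xi_\eps}$.
\end{proof}

Fix $i<\nu$. By the claim and the ccc, there are only countably many $\delta\in C_\xi$ for which some extension of $p$ forces $\dot A_i=\dot B_{\xi_\delta}$. For all other $\delta$, the trivial condition forces that $\dot A_i\cap\dot B_{\xi_\delta}$ is finite. By Lemma \ref{union} we can choose $z>\xi$ and such a $\delta=\delta_i$ in $C_z$ so that $\xi\in T^\delta_z$ and $\dot A_i$ is a $\PP^\delta_z$-name. Lemma \ref{steering}(2) gives $|\Lambda^{\delta_i}_\xi(\dot A_i)|<\lambda$.

Since $\lambda$ is regular, Lemma \ref{steering}(1) provides an $x$ which has no $\xi$-label and lies outside $\bigcup_{i<\nu}\Lambda^{\delta_i}_\xi(\dot A_i)$. Then $X_{\xi,x}$ is forced to be almost disjoint from every $A_i$. It is an infinite pseudo-intersection of $\cW^\kappa_\xi$, so it is also almost disjoint from every column. This contradicts the choice of $p$.
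\end{proof}

\section{Partitions into Compact Sets}

Fix a $\PP$-generic filter $G$. We show that the sets $D_y$, $y\in E$, partition $2^\om$. Only the sets $D_v$ with $v\in R_y$ were taken into account in the definition of $Z_y$. The next lemma will show that the others contain no point of $M_y$.

\begin{lemma}\label{compact}
Let $\delta\in C_z$ and $\xi\in S\cap T^\delta_z$, and let $D\subseteq2^\om$ be a compact set coded in $V^\kappa_\xi$. If $D$ has no point in $V^\delta_\xi$, then it has no point in $V^\delta_z$.
\end{lemma}

\begin{proof}
For $\xi\leq\gamma\leq z$ let $\mathbb{R}_\gamma$ be the part of $\PP^\delta_z$ with coordinates below $\gamma$, and let $N_\gamma=V[G\cap\mathbb{R}_\gamma]$. Then $\mathbb{R}_\gamma\lessdot\PP^\kappa_\gamma$, $N_\xi=V^\delta_\xi$ and $N_z=V^\delta_z$. Suppose that $\gamma$ is least such that $D$ has a point in $N_\gamma$. We find $\beta\in[\xi,\gamma)$ and an infinite tree $U\subseteq2^{<\om}$ in $N_\beta$ such that $[u]\cap D\neq\emptyset$ for all $u\in U$. This is a contradiction, since $U$ has a branch in $N_\beta$ and every branch lies in $D$. Note that the statement $[u]\cap D\neq\emptyset$ is absolute.

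Suppose that $\gamma$ is a limit. Take an $\mathbb{R}_\gamma$-name $\tau$ for an element of $2^\om$ and $p\in G\cap\PP^\kappa_\gamma$ forcing $\tau\in\dot D$. Choose $\beta\in[\xi,\gamma)$ with $p\in\PP^\kappa_\beta$. Let $U$ consist of those $u$ for which some $r\in\mathbb{R}_\gamma$ with $r{\restriction}\beta\in G$ forces $u\subseteq\tau$. This is an infinite tree in $N_\beta$. Each such $r$ is also a condition in the quotient of $\PP^\kappa_\gamma$ over $V^\kappa_\beta$, where it forces $\tau\in[u]\cap D$. So $U$ is as required.

Suppose that $\gamma=\beta+1$. Then $\beta\in T^\delta_z$ and $N_\beta=V^\delta_\beta$. Take a $\QQ^\delta_\beta$-name $\tau\in N_\beta$ for an element of $2^\om$, and $q\in\QQ^\kappa_\beta$ which forces $\tau\in D$ over $V^\kappa_\beta$. If $\beta\notin\Lim$, then $\QQ^\delta_\beta=\QQ^\kappa_\beta$, and we let $U$ consist of those $u$ for which some extension of $q$ forces $u\subseteq\tau$.

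If $\beta\in\Lim$, let $s$ be the stem of $q$. Let $U$ consist of those $u$ such that no condition of $\QQ^\delta_\beta$ with stem $s$ forces $u\not\subseteq\tau$. This is a tree in $N_\beta$. It has nodes of every length, because finitely many conditions with the same stem have a common extension. If $u\in U$, then by Lemma \ref{laver} the condition $q$ is compatible with a condition of $\QQ^\delta_\beta$ forcing $u\subseteq\tau$. Hence $[u]\cap D\neq\emptyset$.
\end{proof}

\begin{thm}\label{partition}
In $V[G]$ the sets $D_y$, $y\in E$, are pairwise disjoint and cover $2^\om$. Consequently $\fa_T\leq\mu$.
\end{thm}

\begin{proof}
Since $Z_y\subseteq D_y$ and $R_y\subseteq y$, we have
\begin{equation}\label{cover}
2^\om\cap M_y\subseteq\bigcup\{D_v:v\in E,\ v\leq y\}.
\end{equation}
By Lemma \ref{union}, the sets $D_y$ therefore cover $2^\om$.

We prove by induction on $y\in E$ that $D_v\cap D_y=\emptyset$ for all $v\in E\cap y$. The compact sets $D_{v,n}$ are coded in $V^\kappa_{y+1}$, and $D_y$ is added by forcing with $\mathbb{F}(Z_y)$ over this model. So it suffices to show that $D_v\cap Z_y=\emptyset$. This is clear if $v\in R_y$.

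Suppose that $v\notin R_y$, and let $\delta=\min C_y$. Then $v+1\notin T^\delta_y$. Let $\xi$ be the least element of $T^\delta_y$ above $v+1$, which exists by (a). Then $T^\delta_\xi=T^\delta_y\cap\xi\subseteq v+1$, so $\xi\in S$ by (a), and $\xi_\delta\leq v$. As $\xi_\delta\in R_y$, in fact $\xi_\delta<v$. By \eqref{cover} and the induction hypothesis at $v$, the set $D_v$ has no point in $M_{\xi_\delta}=V^\delta_\xi$. The sets $D_{v,n}$ are coded in $V^\kappa_\xi$. By Lemma \ref{compact} they have no point in $V^\delta_y=M_y$, and in particular none in $Z_y$.

Each set $D_{y,n}\setminus\bigcup_{j<n}D_{y,j}$ is relatively open in a compact subset of $2^\om$, and so is a countable disjoint union of compact sets. We obtain a partition of $2^\om$ into at most $\mu$ nowhere dense compact sets. It is uncountable by the Baire category theorem.
\end{proof}

We can now prove the main result. The theorem of the introduction is the case $\kappa=\om_1$.

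\begin{thm}\label{main}
Let $\kappa$ be regular and uncountable, and assume $\square_\kappa$ and $\diamondsuit(\{\xi<\kappa^+:\operatorname{cf}\xi=\kappa\})$. Let $\lambda=\lambda^{\aleph_0}>\kappa^+$ be regular. Then there is a ccc generic extension in which
$$\mathfrak{b}=\fa_e=\fa_p=\fa_g=\fa_T=\cofN=\mathfrak{u}=\mathfrak{i}=\smm=\kappa^+<\fa=\mathfrak{c}=\lambda.$$
\end{thm}

\begin{proof}
Work in $V[G]$. By Theorems \ref{mad} and \ref{partition}, $\fa=\mathfrak{c}=\lambda$ and $\fa_T\leq\mu$. The amoeba forcing at $y+1$ adds a null set which covers all null sets coded in $M_y$, see \cite{BJ}. So $\cofN\leq\mu$ by Lemma \ref{union}.

Let $\langle z(\alpha):\alpha<\mu\rangle$ enumerate $\Lim$ increasingly. The sequence $\langle t_{z(\alpha)}:\alpha<\mu\rangle$ is decreasing by \eqref{tower}, and its terms have infinite intersection with all members of $\sB$. Let $Y\subseteq\Omega$, say $Y\in V^\kappa_z$ with $z\in\Lim$. As in the proof of Lemma \ref{Bmax}, either $\Omega\setminus Y\in\cF^\kappa_z$, or $Y\supseteq b\cap Z$ for some $b\in\sB$ and $Z\in\cF^\kappa_z$. So the sequence is a deciding tower, and $\mathfrak{u},\mathfrak{i},\smm\leq\mu$ by Proposition \ref{towers}.

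Next let $z\in\Lim$. The filter $\cH$ contains the complements of the columns. So any condition of $\QQ^\kappa_z$ can be thinned out in such a way that, above the stem, each pair in the $\cH$-part has its first coordinate in a later interval than both coordinates of all earlier such pairs. Hence $H_z$ satisfies (H2) after finitely many pairs are removed. Let $h_\alpha$ be the intersection of this modification of $H_{z(\alpha)}$ with $\hat a_\alpha\times\om$. Then (H1) holds because $H_{z(\alpha)}$ is almost contained in each member of $\cH$. Given $R\subseteq\om\times\om$, take $\alpha$ with $R\in V^\kappa_{z(\alpha)}$. If $R\cap(\hat a_\alpha\times\om)\in\cH^+$, then it has infinite intersection with $H_{z(\alpha)}$, and so with $h_\alpha$. Thus (H3) holds, and $\fa_e,\fa_p,\fa_g\leq\mu$ by Theorem \ref{groups}.

Finally, each $\QQ^\kappa_z$ with $z\in\Lim$ adds a dominating real over $V^\kappa_z$, so $\mathfrak{b}\geq\mu$. The remaining lower bounds follow from the $\ZFC$ inequalities $\mathfrak{b}\leq\nonM\leq\fa_e,\fa_p,\fa_g$ \cite{BSZ}, $\mathfrak{b}\leq\mathfrak{d}\leq\fa_T,\mathfrak{i},\cofN$ \cite{Spinas, Blass}, and $\mathfrak{b}\leq\mathfrak{u}\leq\smm$ \cite{Blass, CFS}.
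\end{proof}

\section{Conclusion and Open Questions}

By Theorem \ref{main}, $\ZFC$ does not bound $\fa$ even by the maximum of $\fa_e$, $\fa_p$, $\fa_g$, $\fa_T$, $\cofN$, $\mathfrak{u}$, $\mathfrak{i}$ and $\smm$. For $\fa_T$ the value $\aleph_2$ is optimal, by \cite{Pelayo} and $\mathfrak{d}\leq\fa_T$. This argument does not apply to the other three relatives of $\fa$.

\begin{question}
Does $\fa_e=\aleph_1$, or $\fa_g=\aleph_1$, imply $\fa=\aleph_1$?
\end{question}

Since $\mathfrak{b},\mathfrak{s}\leq\nonM$, a counterexample would be a model of $\mathfrak{b}=\mathfrak{s}=\aleph_1<\fa$, which Brendle and Raghavan \cite{BR} asked for.

In our model a single hitting sequence gives witnesses for $\fa_e$, $\fa_p$ and $\fa_g$, so the construction does not separate these cardinals from one another.

\begin{question}
Is it consistent that $\fa_g<\fa\leq\fa_e$, or that $\fa_e<\fa\leq\fa_g$?
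\end{question}

Lastly, the levels of Lemma \ref{levels} form chains because every ordinal below $\kappa^+$ has size at most $\kappa$. We do not know how to treat other lengths.

\begin{question}
Can $\kappa^+$ in Theorem \ref{main} be replaced by the successor of a singular cardinal, or by a weakly inaccessible cardinal?
\end{question}

\end{document}
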